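\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\NT}{\mathcal{N}}
\newcommand{\comm}{\mathcal{K}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{The biharmonic Dirichlet problem on Lipschitz domains\\ with $L^p$ data, $p<40/11$, in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Dirichlet problem for the biharmonic equation with boundary data in $L^p$ is shown to be uniquely solvable for $2\le p<40/11$ on bounded Lipschitz domains of every dimension. No exponent $p>4$ has this property, while the ranges in the literature shrink to $p=2$ as the dimension grows. The analysis rests on a local $L^{13/2}$ estimate, valid on arbitrary open sets, which is derived by using a power of the least superharmonic majorant of $|u|^{13/2}$ as a weight. As a further consequence, the clamped biharmonic heat semigroup is bounded on $L^p$, $13/11\le p\le 13/2$, on every open set. An example shows that $13/2$ cannot be replaced by $36/5$ in either of the last two statements.
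\end{abstract}

\section{Introduction}

The biharmonic operator with clamped boundary conditions is the basic model for fourth order problems in plate theory, viscous flow and interface dynamics. It does not satisfy the maximum principle, so that estimates outside the $L^2$ setting are hard to come by when the boundary is not smooth.

The solvability of the biharmonic Dirichlet problem with $L^p$ data on Lipschitz domains in $\R^n$ has been studied for four decades; see \cite{BM,Geng} and the references therein. Dahlberg, Kenig and Verchota \cite{DKV} solved the problem for $p$ close to $2$, and showed that it may fail for any given $p<2$. Pipher and Verchota \cite{PV} proved solvability for all $2\le p<\infty$ when $n=2,3$. They also found counterexamples for $p>6$ when $n=4$, and for $p>4$ when $n\ge5$. Shen \cite{Shen1,Shen2} proved that these two thresholds are sharp for $4\le n\le7$. For $n\ge8$, he obtained in \cite{Shen3} the range
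\begin{equation}\label{shenrange}
2\le p\le 2+\frac{4}{n-\lambda_n},\qquad \lambda_n:=\frac{n+10+2\sqrt{2(n^2-n+2)}}{7}.
\end{equation}
The upper limit is about $3.70$ for $n=8$, $3.42$ for $n=9$ and $2.52$ for $n=20$, and it tends to $2$ as $n\to\infty$. The determination of the sharp range is Problem 3.2.30 in Kenig's list \cite{Kenig}, and it is recorded as open for $n\ge8$ in \cite{Geng}.

A similar loss with the dimension affects the biharmonic heat equation. On an arbitrary open set, the method of Davies \cite{Davies95,Davies97} gives boundedness of the semigroup on $L^p$ for $p$ between $2n/(n+4)$ and $2n/(n-4)$, $n\ge5$.

The results of \cite{Shen2,Shen3} for $n\ge5$ rely on Maz'ya's weighted positivity technique \cite{Mazya}. The equation is tested with $wu$, where $w$ is a power of the distance to a point, and one boundary point is examined at a time. The weight $w=|u|^{p-2}$, which is natural for second order equations, is not available, since higher order operators are not $L^p$-dissipative for $p\ne2$ \cite{LM}.

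In this work we show that the range of solvability does not degenerate with the dimension. More specifically, we prove that the Dirichlet problem is uniquely solvable for
\[
2\le p<\tfrac{40}{11}=3.636\ldots
\]
on Lipschitz domains of any dimension (Theorem \ref{thm:main}). This improves \eqref{shenrange} for every $n\ge9$. We do not reach the exponent $4$, and the sharp range remains undetermined. The main ingredient is a weight adapted to the solution, namely a power of the least superharmonic majorant $\psi$ of $|u|^{13/2}$. At each point, either $\psi$ is harmonic, or $u$ is locally extremal relative to $\psi$. Somewhat unexpectedly, this alternative is enough to write the weighted form as a sum of non-negative terms, with coefficients that do not depend on $n$. The computation uses the Bochner formula for a weighted measure \cite{BE}, and a systematic integration by parts in the spirit of \cite{JM}. It leads to a local estimate on arbitrary open sets (Theorem \ref{thm:local}) and to $L^p$ bounds for the heat semigroup (Corollary \ref{cor:heat}). Both are close to optimal in high dimensions (Proposition \ref{prop:example}).

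The paper is arranged as follows. Section \ref{sec:prelim} fixes the notation and lists the known results to be used. The weighted inequality is derived in Section \ref{sec:weight}, and is applied on arbitrary open sets in Section \ref{sec:local}. Section \ref{sec:lip} treats the Dirichlet problem on Lipschitz domains. A limiting example is given in Section \ref{sec:example}, and Section \ref{sec:final} contains some final comments.

\section{Notation and preliminaries}\label{sec:prelim}

Functions are real-valued. We write $\|\cdot\|$ for the norm of $L^2(\R^n)$, $B(x,r)$ for open balls, and $B_r:=B(0,r)$. Elements of $H^2_0(\Omega)$ are extended by zero. Since the range $2\le p<40/11$ is covered by \cite{PV,Shen1} for $n\le4$, we assume $n\ge5$ throughout, and we set
\begin{equation}\label{constants}
q:=\frac{13}{2},\qquad \alpha:=\frac1q=\frac2{13},\qquad \beta:=1-2\alpha=\frac9{13},\qquad \chi:=\frac{n}{n-4}.
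\end{equation}
The Sobolev inequality then reads $\|\phi\|_{L^{2\chi}(\R^n)}\le C\|\Delta\phi\|$. For a smooth function $\zeta$, we shall use the commutator
\[
\comm_\zeta v:=\Delta(\zeta v)-\zeta\Delta v=2\nabla\zeta\cdot\nabla v+v\Delta\zeta .
\]
If $\zeta$ has compact support and $v,\phi$ are of class $H^2$ near that support, then
\begin{equation}\label{commute}
\int\Delta(\zeta v)\,\Delta\phi\ud x=\int\Delta v\,\Delta(\zeta\phi)\ud x+\int\big(\comm_\zeta v\,\Delta\phi-\Delta v\,\comm_\zeta\phi\big)\ud x .
\end{equation}

Let $\Omega$ be a bounded Lipschitz domain with connected boundary. For $P\in\partial\Omega$ we set $\Sigma(P,r):=B(P,r)\cap\partial\Omega$ and
\[
\NT(F)(P):=\sup\{|F(x)|:x\in\Omega,\ |x-P|<\varkappa\dist(x,\partial\Omega)\},
\]
with $\varkappa$ large and fixed. We write $\NT_r$ if the supremum is further restricted to $|x-P|<r$. Let $W\!A^p$ be the closure in $L^p(\partial\Omega)^{n+1}$ of the arrays $(\phi,\nabla\phi)|_{\partial\Omega}$, $\phi\in C_c^\infty(\R^n)$. We say that $(D)_p$ is \emph{uniquely solvable} if, for each $\dot f\in W\!A^p$, there is exactly one biharmonic function $u$ in $\Omega$ with $\NT(\nabla u)\in L^p(\partial\Omega)$ and $(u,\nabla u)\to\dot f$ non-tangentially almost everywhere, and if
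\[
\|\NT(\nabla u)\|_{L^p(\partial\Omega)}\le C\|\dot f\|_{L^p(\partial\Omega)} .
\]

The following four results are known.

\begin{lemma}[$L^2$ theory \cite{DKV,Verchota}]\label{lem:L2}
The problem $(D)_2$ is uniquely solvable. For data $(\phi,\nabla\phi)|_{\partial\Omega}$ with $\phi\in C_c^\infty(\R^n)$, the solution satisfies $u-\phi\in H^2_0(\Omega)$.
\end{lemma}

\begin{lemma}[Shen's criterion \cite{Shen2}]\label{lem:shen}
Let $p>2$. Suppose that there exist $K\ge2$ and $C,r_0>0$ such that
\begin{equation}\label{RH}
\Big(r^{1-n}\int_{\Sigma(P,r)}\NT_r(\nabla v)^p\ud s\Big)^{1/p}\le C\Big(r^{-n}\int_{\Omega\cap B(P,Kr)}|\nabla v|^2\ud x\Big)^{1/2}
\end{equation}
for all $P\in\partial\Omega$, all $r<r_0$, and all biharmonic $v$ in $\Omega$ with $\NT(\nabla v)\in L^2(\partial\Omega)$ and zero data on $\Sigma(P,Kr)$. Then $(D)_p$ is uniquely solvable.
\end{lemma}

In \cite[Theorem 1.1]{Shen2}, the hypothesis is that the $L^p$ mean of $\NT(\nabla v)$ on $\Sigma(P,r)$ is bounded by a multiple of its $L^2$ mean on $\Sigma(P,2r)$, for zero data on $\Sigma(P,3r)$. As in the applications of the criterion in \cite{Shen1,Shen2}, this follows from \eqref{RH} by a covering argument. The solid integral is dominated by the integral of $\NT(\nabla v)^2$, and the points not seen by $\NT_r$ are dealt with by interior estimates.

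\begin{lemma}[obstacle problem \cite{KS}]\label{lem:obstacle}
Let $F\in C^{1,1}(\R^n)$ be non-negative, compactly supported and not identically zero, and let $\psi$ be its least superharmonic majorant. Then $-\Delta\psi$ is bounded and non-negative, it vanishes outside the compact set $\{\psi=F\}$, and $\psi$ is its Newtonian potential.
\end{lemma}

In particular, $\psi$ is positive and $\psi\in C^1\cap W^{2,s}_{\rm loc}$ for all $s<\infty$. For large $|x|$, it is comparable to $|x|^{2-n}$, and $|\nabla^j\psi|\le C_j|x|^{-j}\psi$.

\begin{lemma}[off-diagonal decay \cite{Davies95,Davies97}]\label{lem:davies}
Let $\Omega\subset\R^n$ be open, and let $A$ be the self-adjoint operator on $L^2(\Omega)$ associated with the form $\|\Delta u\|^2$ on $H^2_0(\Omega)$. Let $T$ be either $(1+A)^{-1}$ or $e^{-A}$. There exist $C,c>0$, depending only on $n$, such that $\|1_ET1_F\|_{L^2\to L^2}\le Ce^{-c\dist(E,F)}$ for all unit cubes $E$ and $F$.
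\end{lemma}

\section{A weighted inequality for the biharmonic operator}\label{sec:weight}

We begin by attaching a weight to a given function.

\begin{definition}[majorant weight]\label{def:weight}
Let $U\in C^{1,1}(\R^n)$ be compactly supported and not identically zero. Let $\psi$ be the least superharmonic majorant of $|U|^q$. We define
\[
w:=\psi^\beta,\qquad g:=\nabla\log\psi,\qquad \|v\|_w^2:=\int wv^2\ud x,\qquad Q:=\int\Delta U\,\Delta(wU)\ud x .
\]
\end{definition}

\begin{theorem}[weighted coercivity]\label{thm:weight}
There exists a constant $C$, depending only on $n$, such that
\begin{equation}\label{coercive}
\|\Delta U\|_w^2+\big\||g|\,|\nabla U|\big\|_w^2+\big\||g|^2U\big\|_w^2+\|w^{-1}\Delta(wU)\|_w^2+\|\Delta(w^{1/2}U)\|^2+\|\psi\|_{L^\chi(\R^n)}\le CQ .
\end{equation}
\end{theorem}

The proof is preceded by two lemmata. We write $U=\psi^\alpha y$, so that $y$ has compact support and $|y|\le1$. We also put
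\[
G:=|g|^2,\quad M:=\nabla^2\log\psi,\quad \sigma:=-\frac{\Delta\psi}{\psi},\quad Y:=\nabla^2y,\quad a:=g\cdot\nabla y,\quad L:=\Delta y+a .
\]
By Lemma \ref{lem:obstacle}, $\sigma\ge0$, and $\sigma=0$ outside the contact set $\{|y|=1\}$. On that set $\nabla y=0$, because $|y|$ attains its maximum there, and hence $Y=0$ almost everywhere on it. Thus, almost everywhere in $\R^n$,
\begin{equation}\label{contact}
\sigma y^2=\sigma,\qquad \sigma\nabla y=0,\qquad \sigma a=\sigma L=0 .
\end{equation}
With $\av{F}:=\int\psi F\ud x$, we abbreviate
\[
I_0:=\av{G|\nabla y|^2},\quad I_1:=\av{aL},\quad I_2:=\av{Gya},\quad I_3:=\av{y\,g\cdot M\nabla y},\quad J_1:=\av{\sigma G},\quad J_2:=\av{\sigma^2}.
\]

\begin{lemma}[representation]\label{lem:repr}
With $c:=\alpha(1-\alpha)=22/169$, we have
\begin{equation}\label{Qrepr}
Q=\av{(L-cGy)^2}-\beta^2\av{a^2}+c(J_1+J_2).
\end{equation}
\end{lemma}

\begin{proof}
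For any real $\kappa$, the product rule gives
\begin{equation}\label{power}
\Delta(\psi^\kappa y)=\psi^\kappa\big(L+(2\kappa-1)a-\kappa(1-\kappa)Gy-\kappa\sigma y\big).
\end{equation}
Since $U=\psi^\alpha y$ and $wU=\psi^{1-\alpha}y$, we find
\[
Q=\big\langle\big(L-cGy-\beta a-\alpha\sigma y\big)\big(L-cGy+\beta a-(1-\alpha)\sigma y\big)\big\rangle .
\]
The assertion follows upon expanding the product and using \eqref{contact}.
\end{proof}

\begin{lemma}[integral identities]\label{lem:ident}
With the above notation,
\begin{align}
\av{GyL}&=-I_0-2I_3, & \av{y\,g\cdot Yg}&=-\av{a^2}-I_3, & \av{y^2g\cdot Mg}&=\tfrac12J_1-I_2,\label{id1}\\
\av{|Y|^2}&=\av{L^2}-I_1, & \av{y\,M\!:\!Y}&=I_1+I_3,\label{id2}\\
\av{|M|^2}&=\tfrac12J_1+J_2, & \av{(1-y^2)|M|^2}&=I_2+2I_3 .\label{id3}
\end{align}
\end{lemma}

\begin{proof}
For a vector field $X$, let $\dv_\psi X:=\dv X+g\cdot X$. Then $\dv_\psi g=-\sigma$ and $\dv_\psi\nabla y=L$. We shall use
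\begin{equation}\label{bochner}
\av{\dv_\psi X}=0,\qquad \av{\dv_\psi X\,\dv_\psi X'}=\Big\langle\sum_{i,j}\partial_iX_j\,\partial_jX'_i-X\cdot MX'\Big\rangle .
\end{equation}
For smooth functions, the second formula results from two integrations by parts. Neither formula contains derivatives of $X$, $X'$ or $g$ beyond the first, so both extend by mollification to the bounded $H^1_{\rm loc}$ fields used below. These fields have compact support, except for $g$ and $Gg$. For those two, the boundary terms on $\partial B_R$ are $O(R^{-2})$.

We apply the first formula in \eqref{bochner}, together with \eqref{contact}. The fields $Gy\nabla y$, $yag$ and $y^2Gg$ give the three identities \eqref{id1}, respectively. The fields $|\nabla y|^2g$, $a\nabla y$ and $Gg$ give, in this order,
\begin{equation}\label{aux}
\av{g\cdot Y\nabla y}=0,\qquad \av{\nabla y\cdot M\nabla y}=-I_1,\qquad \av{g\cdot Mg}=\tfrac12J_1 .
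\end{equation}
Next, we apply the second formula to the pairs $(\nabla y,\nabla y)$, $(\nabla y,yg)$, $(g,g)$ and $(g,y^2g)$, to get
\begin{align*}
\av{L^2}&=\av{|Y|^2}-\av{\nabla y\cdot M\nabla y}, & I_1&=\av{y\,M\!:\!Y}+\av{g\cdot Y\nabla y}-I_3,\\
J_2&=\av{|M|^2}-\av{g\cdot Mg}, & J_2&=\av{y^2|M|^2}+2I_3-\av{y^2g\cdot Mg}.
\end{align*}
In view of \eqref{aux}, the first line is \eqref{id2}. The second line, with \eqref{aux} and the last identity in \eqref{id1}, yields \eqref{id3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weight}]
We have $c=110/845$ and $\beta^2=405/845$. Let $\theta_1:=56/845$ and $\theta_2:=119/845$, and consider the non-negative quantities
\[
T_1:=\big\langle\big(L+\theta_1Gy+\tfrac25a\big)^2\big\rangle,\qquad
T_2:=\big\langle\big|Y+\tfrac25yM+\theta_2\,y\,g\otimes g\big|^2\big\rangle .
\]
Expanding the squares, and using \eqref{Qrepr}, \eqref{id1} and \eqref{id2}, we obtain
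\begin{align*}
Q&=\av{L^2}+c^2\av{G^2y^2}+2c(I_0+2I_3)-\beta^2\av{a^2}+c(J_1+J_2),\\
T_1&=\av{L^2}+\theta_1^2\av{G^2y^2}-2\theta_1(I_0+2I_3)+\tfrac4{25}\av{a^2}+\tfrac45I_1+\tfrac45\theta_1I_2,\\
T_2&=\av{L^2}-I_1+\theta_2^2\av{G^2y^2}+\tfrac4{25}\av{y^2|M|^2}+\tfrac45(I_1+I_3)\\
&\qquad-2\theta_2\big(\av{a^2}+I_3\big)+\tfrac45\theta_2\big(\tfrac12J_1-I_2\big).
\end{align*}
The terms $\av{L^2}$ and $I_1$ cancel in $Q-\frac15T_1-\frac45T_2$. The other coefficients, multiplied by $845$, are listed below; all decimals are exact.
\[
\begin{array}{ll@{\qquad\quad}ll}
\av{G^2y^2}: & (12100-627.2-11328.8)/845, & I_0: & 220+22.4,\\[2pt]
\av{a^2}: & -405-27.04+190.4, & I_2: & -8.96+76.16,\\[2pt]
I_3: & 440+44.8-540.8+190.4, & \av{y^2|M|^2}: & -108.16,\\[2pt]
J_1: & 110-38.08, & J_2: & 110 .
\end{array}
\]
Therefore,
\begin{equation}\label{sos}
\begin{aligned}
845\,Q={}&169\,T_1+676\,T_2+\tfrac{144}{845}\av{G^2y^2}+242.4\,I_0-241.64\,\av{a^2}\\
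&+67.2\,(I_2+2I_3)-108.16\,\av{y^2|M|^2}+71.92\,J_1+110\,J_2 .
\end{aligned}
\end{equation}
The Cauchy--Schwarz inequality gives $\av{a^2}\le I_0$. Since $|y|\le1$, the identities \eqref{id3} give $I_2+2I_3\ge0$ and $\av{y^2|M|^2}\le\frac12J_1+J_2$. We arrive at
\begin{equation}\label{lower}
845\,Q\ge169\,T_1+\tfrac{144}{845}\av{G^2y^2}+0.76\,I_0+17.84\,J_1+1.84\,J_2 .
\end{equation}
All the terms on the right are non-negative. Hence $\av{L^2}$, $I_0$, $J_2$ and, by \eqref{id3}, $\av{|M|^2}$ are bounded by a multiple of $Q$. Moreover, $G=-\tr M-\sigma$, so that $G^2\le2n|M|^2+2\sigma^2$. Consequently,
\[
\av{L^2+G|\nabla y|^2+G^2+\sigma^2}\le CQ .
\]
The first five terms in \eqref{coercive} are now estimated using $\nabla U=\psi^\alpha(\nabla y+\alpha yg)$ and \eqref{power} with $\kappa=\alpha$, $1-\alpha$ and $1/2$. For the last one, we note that $\Delta\psi^{1/2}=-\psi^{1/2}(G/4+\sigma/2)$. The decay of $\psi$ allows us to apply the Sobolev inequality to $\psi^{1/2}$, and this completes the proof.
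\end{proof}

\section{Estimates on arbitrary open sets}\label{sec:local}

In this section, $\Omega\subset\R^n$ is any open set and $\mu\in\{0,1\}$. Constants do not depend on $\Omega$. Given a ball $B$, we call $v\in H^2(B)$ a \emph{local solution in $B$ with source $f$} if $\zeta v\in H^2_0(\Omega\cap B)$ for all $\zeta\in C_c^\infty(B)$, and
\begin{equation}\label{weak}
\int(\Delta v\,\Delta\phi+\mu v\phi)\ud x=\int f\phi\ud x\qquad\forall\phi\in H^2_0(\Omega\cap B).
\end{equation}

\begin{theorem}[local $L^{13/2}$ estimate]\label{thm:local}
Let $v$ be a local solution in $B_2$ with source $f\in L^q(B_2)$. Then there exists $\Phi\in H^2_0(\Omega\cap B_2)$ such that $|v|^q\le\Phi^2$ almost everywhere in $B_1$, and
\begin{equation}\label{localest}
\|v\|_{L^{q\chi}(B_1)}+\|\Delta\Phi\|^{2/q}\le C\big(\|v\|_{L^2(B_2)}+\|f\|_{L^q(B_2)}\big),
\end{equation}
with $C$ depending only on $n$.
\end{theorem}

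We first consider solutions which are known to be regular.

\begin{lemma}[Caccioppoli-type inequality]\label{lem:cacc}
Let $v$ be a local solution in $B_{7/4}$ with source $f\in L^q(B_2)$, and suppose that $v\in C^{1,1}(\overline{B_{3/2}})$. Let $1\le r<R\le3/2$ and $\delta:=R-r$. Then there exists $\Phi\in H^2_0(\Omega\cap B_2)$ such that $|v|^q\le\Phi^2$ in $B_r$, and
\[
\|v\|_{L^{q\chi}(B_r)}+\|\Delta\Phi\|^{2/q}\le C\big(\delta^{-2}\|v\|_{L^q(B_R)}+\|f\|_{L^q(B_2)}\big).
\]
\end{lemma}

\begin{proof}
Choose $\varphi\in C_c^\infty(B_R)$ with $0\le\varphi\le1$, $\varphi=1$ on $B_r$, and $|\nabla^j\varphi|\le C\delta^{-j}$ for $j=1,2$. Put $\zeta:=\varphi^2$ and $U:=\zeta v$. We may assume that $U\not\equiv0$, and we adopt Definition \ref{def:weight}. The function $\Phi:=w^{1/2}U=\psi^{1/2}y$ belongs to $H^2_0(\Omega\cap B_2)$, and $|U|^q=\psi|y|^q\le\Phi^2$. By \eqref{coercive} and the Sobolev inequality, it suffices to bound $Q^\alpha$.

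We test \eqref{weak} with $\zeta wU$ and discard the non-negative term $\mu\|U\|_w^2$. Then \eqref{commute} gives
\begin{equation}\label{tested}
Q\le\int\big(\comm_\zeta v\,\Delta(wU)-\Delta v\,\comm_\zeta(wU)\big)\ud x+\int|f|\,w|U|\ud x .
\end{equation}
Let $X:=\delta^{-1}\big\|\varphi|\nabla v|\big\|_w$ and $Z:=\delta^{-2}\|1_{B_R}v\|_w$. An integration by parts shows that
\[
\delta^2X^2=-\int wv\,(\Delta U+\beta g\cdot\nabla U)\ud x-2\int w\varphi v\,\nabla\varphi\cdot\nabla v\ud x\le C\delta^2Z\,(Q^{1/2}+X),
\]
where \eqref{coercive} has been used. Also, $\delta^{-2}\big\|\varphi|g|v\big\|_w^2\le Z\,\|GU\|_w\le CZQ^{1/2}$. Hence
\[
X+\delta^{-1}\big\|\varphi|g|v\big\|_w\le C\Theta,\qquad \Theta:=Z+Q^{1/4}Z^{1/2}.
\]
It follows that $\|\comm_\zeta v\|_w\le C\Theta$, and thus $\|\zeta\Delta v\|_w\le C(Q^{1/2}+\Theta)$. Furthermore,
\[
|\comm_\zeta(wU)|\le Cw\zeta\big(\delta^{-1}\varphi|\nabla v|+\delta^{-1}\varphi|g||v|+\delta^{-2}|v|\big).
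\]
The first integral in \eqref{tested} is, therefore, at most $C(Q^{1/2}+\Theta)\Theta$, and Young's inequality yields
\[
Q\le CZ^2+2\int|f|\,w|U|\ud x .
\]
Finally, $\int_{B_2}\psi\ud x\le CQ$ by \eqref{coercive}, and $w|U|\le\psi^{1-\alpha}$. H\"older's inequality gives
\[
Q\le C\delta^{-4}Q^{1-2\alpha}\|v\|_{L^q(B_R)}^2+CQ^{1-\alpha}\|f\|_{L^q(B_2)} .
\]
Since $Q$ is finite, the bound for $Q^\alpha$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Suppose first that $v$ is as in Lemma \ref{lem:cacc}. Interpolating $L^q$ between $L^2$ and $L^{q\chi}$, we find, for some $k=k(n)$ and all $1\le r<R\le3/2$,
\[
\|v\|_{L^{q\chi}(B_r)}\le\tfrac12\|v\|_{L^{q\chi}(B_R)}+C(R-r)^{-k}\|v\|_{L^2(B_{3/2})}+C\|f\|_{L^q(B_2)} .
\]
As $v$ is bounded, the standard iteration \cite[Chapter V, Lemma 3.1]{Giaquinta} bounds $\|v\|_{L^{q\chi}(B_{5/4})}$ by the right-hand side of \eqref{localest}. Lemma \ref{lem:cacc} with $r=1$ and $R=5/4$ then gives the assertion.

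In general, we exhaust $\Omega\cap B_2$ by an increasing sequence of smooth open sets $\Omega_j$. We choose smooth $f_j\to f$ in $L^q(B_2)$, and $\zeta_0\in C_c^\infty(B_2)$ equal to $1$ on $B_{7/4}$. Let $v_j\in H^2_0(\Omega_j)$ be the weak solution of
\[
(\Delta^2+\mu)v_j=(\Delta^2+\mu)(\zeta_0v)+f_j-f\quad\text{in }\Omega_j .
\]
Then $v_j\to\zeta_0v$ in $H^2(\R^n)$. Moreover, $v_j$ is a local solution in $B_{7/4}$, relative to $\Omega_j$, with source $f_j$. By elliptic regularity, it is smooth up to $\partial\Omega_j\cap B_{7/4}$, so its extension by zero lies in $C^{1,1}(\overline{B_{3/2}})$. The corresponding functions $\Phi_j$ are bounded in $H^2_0(\Omega\cap B_2)$. Along a subsequence, $v_j$ and $\Phi_j$ converge weakly and almost everywhere, and \eqref{localest} passes to the limit.
\end{proof}

\begin{corollary}[biharmonic heat semigroup]\label{cor:heat}
Let $A$ be as in Lemma \ref{lem:davies}, and suppose that $\max\{p,p/(p-1)\}<13n/(2n-8)$. Then
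\[
\sup_{t>0}\|e^{-tA}\|_{L^p\to L^p}\le C,
\]
with $C$ depending only on $n$ and $p$. In particular, this holds for $13/11\le p\le13/2$.
\end{corollary}

\begin{proof}
Let $T:=(1+A)^{-1}$ and $f\in L^2\cap L^q$. We cover $\R^n$ by unit balls centred on a lattice, and apply Theorem \ref{thm:local} with $\mu=1$ to $v=Tf$ in each of them. The local $L^2$ norms of $Tf$ are estimated by Lemma \ref{lem:davies} and H\"older's inequality. Summing, we see that $T$ is bounded from $L^q$ to $L^{q\chi}$. It is also bounded from $L^2$ to $L^2\cap L^{2\chi}$ and, by interpolation, from $L^s$ to $L^{s\chi}$ for $2\le s\le q$.

Hence, for some $k=k(n)$, both $T^k$ and $e^{-A}=T^k(1+A)^ke^{-A}$ are bounded from $L^2$ to $L^{q\chi}$. Interpolation with Lemma \ref{lem:davies} gives, for $2\le p<q\chi$ and unit cubes $E$, $F$,
\[
\|1_Ee^{-A}1_F\|_{L^2\to L^p}\le Ce^{-c\dist(E,F)} .
\]
Summation over a partition into unit cubes shows that $e^{-A}$ is bounded on $L^p$. The constants do not depend on $\Omega$, so the bound for $e^{-tA}$ follows by dilation. The case $p<2$ follows by duality.
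\end{proof}

\section{The Dirichlet problem on Lipschitz domains}\label{sec:lip}

We can now state the main result.

\begin{theorem}[$L^p$ solvability]\label{thm:main}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain with connected boundary. Then $(D)_p$ is uniquely solvable for all $2\le p<40/11$.
\end{theorem}

The proof compares two estimates in thin layers along the boundary. The first is a consequence of Theorem \ref{thm:local}. The second comes from the translation argument of Savar\'e \cite{Savare}, which we include for completeness. For a Lipschitz function $\gamma$ on $\R^{n-1}$, we set
\[
E:=\{x:x_n>\gamma(x')\},\qquad \Lambda_h:=\{x:0<x_n-\gamma(x')<h\}.
\]

\begin{lemma}[boundary layer estimates]\label{lem:layer}
Let $v$ be a local solution in $B_2$, relative to $E$, with $\mu=0$ and $f=0$. Put $m:=\|v\|_{L^2(B_2)}$. Then, for all $h>0$ and $2\le p\le q$,
\begin{equation}\label{layer}
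\int_{\Lambda_h\cap B_1}|v|^p\ud x\le Ch^{5-\theta}m^p,\qquad \theta:=\frac{p-2}{q-2}=\frac29(p-2).
\end{equation}
\end{lemma}

\begin{proof}
By H\"older's inequality, it is enough to treat $p=q$ and $p=2$. Integrating twice along vertical segments, we have
\begin{equation}\label{vertical}
\int_{\Lambda_h}\phi^2\ud x\le h^4\int_{\Lambda_h}|\partial_n^2\phi|^2\ud x\qquad\forall\phi\in H^2_0(E).
\end{equation}
Taking for $\phi$ the function $\Phi$ of Theorem \ref{thm:local} settles the case $p=q$.

For $p=2$, let $\zeta\in C_c^\infty(B_{3/2})$ be equal to $1$ on $B_1$, and let $W:=\zeta v$. The usual Caccioppoli inequality gives $\|v\|_{H^2(B_{3/2})}\le Cm$. We apply \eqref{commute} and \eqref{weak}, and integrate by parts once in the term containing $\comm_\zeta v$, to get
\[
\Big|\int\Delta W\,\Delta\phi\ud x\Big|\le Cm\,\|\phi\|_{H^1(\R^n)}\qquad\forall\phi\in H^2_0(E).
\]
The translate $W_h(x):=W(x-he_n)$ belongs to $H^2_0(E)$, vanishes on $\Lambda_h$, and satisfies $\|\Delta W_h\|=\|\Delta W\|$. Therefore,
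\[
\int_{\Lambda_h}|\partial_n^2W|^2\ud x\le\|\Delta(W-W_h)\|^2=2\int\Delta W\,\Delta(W-W_h)\ud x\le Cm\,\|W-W_h\|_{H^1(\R^n)}\le Chm^2 .
\]
Now \eqref{vertical}, with $\phi=W$, gives \eqref{layer} for $p=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In view of Lemma \ref{lem:L2}, we may take $2<p<40/11$. We verify \eqref{RH} with $K=32$. If $r_0$ is small, then after a rigid motion and a dilation we have $P=0$, $r=1/8$ and $\Omega\cap B_4=E\cap B_4$. Here $\gamma(0)=0$, and the Lipschitz constant of $\gamma$ depends only on $\Omega$.

The data of $v$ vanish on $\Sigma(0,4)$. They are, therefore, the limit in $W\!A^2$ of the arrays of smooth functions vanishing in $B_2$: it suffices to multiply any approximating sequence by a fixed cut-off function. By Lemma \ref{lem:L2}, the gradients of the corresponding solutions converge to $\nabla v$ in $L^2(\Omega)$, and locally uniformly. By Fatou's lemma, it is enough to prove \eqref{RH} for these solutions. Thus, we may assume that $v$, extended by zero, satisfies the hypotheses of Lemma \ref{lem:layer}. It vanishes on a fixed proportion of $B_2$, so Poincar\'e's inequality gives $m\le C\|\nabla v\|_{L^2(\Omega\cap B_2)}$.

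Let $P'\in\Sigma(0,1/8)$, and let $x$ be a point of the approach region of $P'$ with $h/2\le|x-P'|<h$, where $h=2^{-j}$, $j\ge3$. Interior estimates for biharmonic functions give
\[
|\nabla v(x)|^p\le Ch^{-p-n}\int_{\Omega\cap B(P',2h)}|v|^p\ud z .
\]
We sum over $j$ and integrate with respect to $P'$. Fubini's theorem and \eqref{layer} imply
\[
\int_{\Sigma(0,1/8)}\NT_{1/8}(\nabla v)^p\ud s\le C\sum_{h=2^{-j}}h^{-p-1}\int_{\Lambda_{Ch}\cap B_1}|v|^p\ud x\le Cm^p\sum_{h=2^{-j}}h^{4-p-\theta}.
\]
The series converges, since $p+\frac29(p-2)<4$ is equivalent to $p<40/11$. This proves \eqref{RH}, and the result follows from Lemma \ref{lem:shen}.
\end{proof}

\begin{remark}
Kilty and Shen \cite{KiltyShen} proved that the solvability of $(D)_p$ is equivalent to that of the biharmonic regularity problem with the conjugate exponent. The regularity problem is, therefore, uniquely solvable in $L^s$ for $40/29<s\le2$, in every dimension.
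\end{remark}

\section{A limiting example}\label{sec:example}

We now show that the exponent $13/2$ leaves little room for improvement. The example is a radial cardinal spline (cf.\ \cite{Schoenberg}), whose nodal spheres are replaced by small holes in the manner of \cite{CM}.

\begin{proposition}[upper bound for the exponent]\label{prop:example}
There exists $p<36/5$ with the following property. For all large $n$, there are $f\in C_c^\infty(B_1)$ and open sets $\Omega_k\subset B_1$ such that the solutions $u_k\in H^2_0(\Omega_k)$ of $\Delta^2u_k=f$ are unbounded in $L^p(B_1)$.
\end{proposition}

\begin{proof}
Let $\nu:=(n-4)/2$, $\ell:=9/2$ and $t:=-\log|x|$. A radial function $|x|^{-\nu}z(t)$ is biharmonic where $(\partial_t^2-\nu^2)(\partial_t^2-(\nu+2)^2)z=0$. For $0\le\kappa<1$, we define
\[
z_\kappa(t):=\sum_{j\in\mathbb Z}(-1)^je^{-\kappa\ell j}\,b(t-j\ell/\nu),\qquad
b(t):=\tfrac12\big((\nu+2)e^{-\nu|t|}-\nu e^{-(\nu+2)|t|}\big).
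\]
This function is of class $C^2$, and it solves the differential equation away from the points $j\ell/\nu$, where its third derivative jumps. Moreover, $z_\kappa(t+\ell/\nu)=-e^{-\kappa\ell}z_\kappa(t)$.

We have $0<b(t/\nu)\le(1+|t|)e^{-|t|}$, with equality in the limit $n\to\infty$. Hence
\[
z_\kappa(0)\to1-H\big(e^{-(1-\kappa)\ell}\big)-H\big(e^{-(1+\kappa)\ell}\big),\qquad H(s):=\frac{s}{1+s}+\frac{\ell s}{(1+s)^2}.
\]
The limit is positive for $\kappa=0$. It is negative for $\kappa=13/18$, because $H(s)>1$ for $s>2/7$, and $e^{-5/4}>2/7$. We fix $\kappa_0<13/18$ for which it is still negative, and we fix $p$ with $2/(1-\kappa_0)<p<36/5$. For large $n$, there exists $\kappa\in(0,\kappa_0)$ with $z_\kappa(0)=0$. The function $v:=|x|^{-\nu}z_\kappa(t)$ then vanishes on the spheres $S_j:=\{|x|=e^{-j\ell/\nu}\}$, and
\[
v(e^{-\ell/\nu}x)=-e^{(1-\kappa)\ell}v(x).
\]
Thus $v\in H^2(B_1)$, since $\kappa>0$, and $v\notin L^p(B_1)$ as soon as $p(1-\kappa_0)\nu\ge n$.

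Let $\zeta\in C_c^\infty(B_1)$ be equal to $1$ near the closed ball bounded by $S_1$, and let $u:=\zeta v$. Away from the origin, $\Delta^2u$ is the sum of a function $f\in C_c^\infty(B_1)$ and of measures carried by the spheres $S_j$. The origin can be removed by cut-off functions, as $n\ge5$. Therefore, $u$ is the unique minimiser of $\mathcal F(\phi):=\frac12\|\Delta\phi\|^2-\int f\phi\ud x$ in
\[
\mathcal H:=\{\phi\in H^2_0(B_1):\phi=0\text{ on }S_j\text{ for all }j\ge1\}.
\]

To define $\Omega_k$, we choose a maximal $d$-separated set of points on each of $S_1,\dots,S_k$. We remove from $B_1$ the closed balls of radius $\rho$ centred at these points, where $\rho^{n-3}=d^{n-1}$. Cutting $u$ off near one such ball changes it by $O(\rho^{n-2})$ in the squared $H^2$ norm, since $u$ vanishes at the centre. There are $O(\rho^{3-n})$ balls, the implied constants depending on $k$. So, if $d=d_k$ tends to zero fast enough, then $\limsup\mathcal F(u_k)\le\mathcal F(u)$.

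Conversely, if $\phi\in H^2$ vanishes on $B(x_0,\rho)$, the Sobolev and Poincar\'e inequalities give
\[
\int_{B(x_0,2d)}\phi^2\ud x\le Cd^n\rho^{4-n}\int_{B(x_0,2d)}\big(|\nabla^2\phi|^2+d^{-2}|\nabla\phi|^2\big)\ud x .
\]
We note that $d^n\rho^{4-n}=d\rho$, and we sum over the centres lying on $S_j$. The trace inequality then yields
\[
\|u_k\|_{L^2(S_j)}^2\le C_j\,(d+\rho/d)\,\|u_k\|_{H^2(B_1)}^2\to0\qquad\text{as }k\to\infty,
\]
because $(u_k)$ is bounded in $H^2_0(B_1)$. Every weak limit of $(u_k)$ thus lies in $\mathcal H$ and minimises $\mathcal F$ there, so it equals $u$. Since $u\notin L^p(B_1)$, the proof is complete.
\end{proof}

\begin{remark}
It follows that Theorem \ref{thm:local} is false for $q=36/5$ in high dimensions. The same is true of a bound for $e^{-tA}$ on $L^{36/5}$ which is uniform in $t$ and $\Omega$. Indeed, the semigroup decays exponentially in $L^2$, uniformly over subsets of $B_1$. By interpolation, $u_k=\int_0^\infty e^{-tA}f\ud t$ would then be bounded in $L^p(B_1)$.
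\end{remark}

\section{Concluding remarks}\label{sec:final}

The biharmonic Dirichlet problem on Lipschitz domains has been shown to be uniquely solvable in $L^p$ for $2\le p<40/11$, independently of the dimension. The supremum of the exponents that are admissible in all dimensions thus lies between $40/11$ and $4$. For the local estimate on arbitrary open sets, and for uniform bounds on the heat semigroup, the corresponding supremum lies between $13/2$ and $36/5$.

A local estimate with exponent $q$ leads, by the argument of Section \ref{sec:lip}, to the range $p<4-2/(q-1)$. By Proposition \ref{prop:example}, this route cannot go beyond $114/31=3.677\ldots$ in high dimensions. Reaching the exponent $4$, if it is indeed the sharp one, will therefore require the Lipschitz geometry to enter the weighted inequality itself. This remains open.

\end{document}
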